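\documentclass[a4paper,11pt]{article}
\usepackage[a4paper,hmargin={2.5cm,2.5cm},vmargin={3cm,3cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\db}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{statement}{Statement}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{center}
\large\textbf{Classification of all bounded solutions of the elliptic sine-Gordon equation on the plane}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\textbf{Abstract.} We classify the bounded solutions of $\Delta u+\sin u=0$ on $\R^2$, with no assumption on the Morse index, the energy or the behavior at infinity: they are parametrized by the holomorphic self-maps of the unit disc that are real at the origin. Solutions with linear energy growth correspond to finite Blaschke products and are dense. Solutions that decay like $|x|^{-1/2}$ in the mean correspond to the Szeg\H{o} class.

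\section{Introduction}

The subject of this paper is the elliptic sine-Gordon equation
\begin{equation}\label{SG}
\Delta u+\sin u=0,\qquad u=u(x)\in\R,\quad x=(x_1,x_2)\in\R^2 .
\end{equation}
We identify $\R^2$ with $\mathbb{C}$. We write $x\cdot\zeta$ for the scalar product, $B_R$ for the disc $|x|<R$, $\D$ for the open unit disc and $\T$ for the unit circle, and we put
\begin{equation}
\partial=\partial_{x_1}-i\partial_{x_2},\qquad \db=\partial_{x_1}+i\partial_{x_2},\qquad\text{so that }\ \Delta=\partial\db .
\end{equation}

After a Lorentz transformation and a shift by $\pi$, equation (\ref{SG}) describes the travelling waves with speed less than $1$ of the sine-Gordon equation in dimension $2+1$. It is also the Allen--Cahn equation $\Delta u=W'(u)$ with the potential $W(u)=1+\cos u$. By a theorem of Modica \cite{Mo}, every bounded solution satisfies $|\nabla u|^2\leqslant 2W(u)$. Hence, modulo $2\pi$, it is either the constant $\pi$ or an element of
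\[
\mathcal U=\{u\in C^\infty(\R^2)\colon \Delta u+\sin u=0,\ |u|<\pi\}.
\]

Entire solutions of Allen--Cahn equations on the plane have been classified under additional hypotheses. Monotone solutions are one-dimensional \cite{GG}. Solutions with finitely many ends were constructed in \cite{DKPW}, and a solution of finite Morse index has finitely many ends and linear energy growth \cite{WW}. For (\ref{SG}) the strongest result known to us is that of Liu and Wei \cite{LW}. They proved by inverse scattering that every solution of finite Morse index is an explicit multi-soliton; see \cite{CM} for an application to min-max geodesics. Many solutions have infinite index, for example the radial ones \cite{IN} and the periodic ones; see also \cite{KLW} for singly periodic solutions of the Allen--Cahn equation. To our knowledge, the set of all bounded solutions on the plane has not been described for any equation of Allen--Cahn type. We describe it for (\ref{SG}).

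Let $\mathcal S$ be the set of holomorphic maps $f\colon\D\to\D$ with $f(0)\in\R$. We give $\mathcal U$ and $\mathcal S$ the topology of locally uniform convergence. The Schur parameters of $f$ are the numbers $f_n(0)$, where
\begin{equation}\label{schur}
f_0=f,\qquad f_{n+1}(\lambda)=\frac1\lambda\,\frac{f_n(\lambda)-f_n(0)}{1-\overline{f_n(0)}f_n(\lambda)} .
\end{equation}
The algorithm stops if $|f_N(0)|=1$, which happens exactly when $f$ is a Blaschke product of degree $N$. In all other cases we set $\deg f=\infty$. Our main result is the following.

\begin{theorem}\label{main}
For $u\in\mathcal U$ put
\begin{equation}\label{rec}
\gamma_0=\sin\frac u2,\qquad \gamma_{n+1}=\frac{\partial\gamma_n}{1-|\gamma_n|^2}.
\end{equation}
\begin{enumerate}
\item Either $|\gamma_n|<1$ on $\R^2$ for all $n$, or there is $N\geqslant1$ such that $|\gamma_n|<1$ on $\R^2$ for $n<N$ and $\gamma_N$ is a constant of modulus one.
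\item Let $f_u$ be the function with Schur parameters $\gamma_n(0)$. Then $u\mapsto f_u$ is a homeomorphism of $\mathcal U$ onto $\mathcal S$.
\end{enumerate}
\end{theorem}

Together with Lemma \ref{grad} below, this classifies all solutions of (\ref{SG}) with bounded gradient. Item 1 is an infinite sequence of sharp pointwise estimates, each with its own rigidity statement. The estimate $|\gamma_1|\leqslant1$ is Modica's, and its equality case is due to \cite{CGS}. The next one reads
\[
\Bigl|\,2\cos\frac u2\;\partial^2u+\sin\frac u2\;(\partial u)^2\Bigr|\leqslant 4\cos^2\frac u2-|\nabla u|^2 .
\]

The next two theorems determine the size of $u$ at infinity from $f_u$.

\begin{theorem}\label{degree}
For every $u\in\mathcal U$,
\begin{equation}\label{deg_formula}
\lim_{R\to\infty}\frac1{8R}\int_{B_R}(1+\cos u)\,dx=\deg f_u .
\end{equation}
If $\deg f_u=N<\infty$, then there are numbers $c_j>0$ and distinct points $\zeta_j\in\T$, $1\leqslant j\leqslant 2N$, with $\zeta_{j+N}=-\zeta_j$, such that
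\begin{equation}\label{explicit}
\sin\frac u2=\gamma_N\,\frac{\sum_{|I|=N}w_I\prod_{j\in I}\zeta_j}{\sum_{|I|=N}w_I},\qquad
w_I(x)=\prod_{j\in I}c_je^{x\cdot\zeta_j}\prod_{j,k\in I,\ j<k}|\zeta_j-\zeta_k|^2,
\end{equation}
where $I\subset\{1,\dots,2N\}$. Moreover, for every $u\in\mathcal U$ and every $N\geqslant1$ there is $u_N\in\mathcal U$ with $\deg f_{u_N}\leqslant N$ and
\begin{equation}\label{approx}
\Bigl|\sin\frac{u(x)}2-\sin\frac{u_N(x)}2\Bigr|\leqslant\frac{2\,(3|x|)^N}{N!},\qquad x\in\R^2 .
\end{equation}
\end{theorem}

Thus the solutions classified in \cite{LW} correspond to finite Blaschke products, and every element of $\mathcal U$ is a locally uniform limit of the explicit solutions (\ref{explicit}).

\begin{theorem}\label{planch}
Let $u\in\mathcal U$. Then $\sup_{R>0}R^{-1}\int_{B_R}u^2dx<\infty$ if and only if $\ln(1-|f_u|^2)\in L^1(\T)$. In this case
\begin{equation}\label{planch_formula}
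\lim_{R\to\infty}\frac1{2R}\int_{B_R}\sin^2\frac u2\,dx=\ln\bigl(1-f_u(0)^2\bigr)-\frac1\pi\int_0^{2\pi}\ln\bigl(1-|f_u(e^{i\theta})|^2\bigr)\,d\theta .
\end{equation}
\end{theorem}

The linearization of Theorem \ref{planch} at $u=0$ is the Agmon--H\"ormander theorem for the Helmholtz equation \cite{AH}. Theorem \ref{planch} needs no smallness; compare \cite{GHSZ}, where small solutions of Helmholtz equations with nonlinearities of higher order are constructed.

The proof of Theorem \ref{main} adapts the argument by which Kazeykina \cite{K}, following Novikov \cite{Nov}, excluded localized solitons of the Novikov--Veselov equation. For a soliton, the time evolution is a translation. Comparing the actions of the two on the scattering data forces the eigenfunctions to be holomorphic in the spectral parameter. For (\ref{SG}) any direction can serve as space, and the evolution in another direction is again a translation. Since we assume no decay, we take Weyl functions on rays as scattering data. Translations keep these data in a bounded region, whereas the evolution expels from it all values but one. This comparison yields the holomorphic function $f_u$.

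For solutions with finitely many ends, a counterpart of this step is the vanishing of the reflection coefficient in \cite{LW}, which builds on \cite{GL}. The idea of describing nondecaying reflectionless potentials by a single analytic function goes back to the theory of KdV, see \cite{Ma}.

Section \ref{data_section} introduces the scattering data and collects the classical facts that we use. Theorem \ref{main} is proved in Section \ref{main_section}, and Theorems \ref{degree}, \ref{planch} in Section \ref{size_section}. The lemmas are proved in Section \ref{lemmas_section}, and three algebraic identities are checked in the Appendix.

\section{Scattering data and Schur parameters}\label{data_section}

For $u\in\mathcal U$ put
\[
a=\sin\frac u2,\qquad b=\frac{\partial u}{2\cos(u/2)} .
\]
Then $|a|<1$, and $|b|\leqslant1$ by Modica's estimate (see also Lemma \ref{grad}). The definitions and equation (\ref{SG}) give
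\begin{equation}\label{ab}
\partial a=(1-a^2)b,\qquad \db b=-(1-|b|^2)a .
\end{equation}
For $\lambda\neq0$ consider the linear system $\partial\psi=U\psi$, $\db\psi=V\psi$ for $\psi=(\psi_1,\psi_2)^t$, where
\begin{equation}\label{lax}
U=\begin{pmatrix}\frac12(\lambda^{-1}+ab)&-a\lambda^{-1}\\ b&-\frac12(\lambda^{-1}+ab)\end{pmatrix},\qquad
V=\begin{pmatrix}-\frac12(\lambda+a\bar b)&\bar b\\ -a\lambda&\frac12(\lambda+a\bar b)\end{pmatrix}.
\end{equation}
By (\ref{ab}) this system is compatible (see the Appendix). Its solutions on $\R^2$, which we call eigenfunctions, therefore form a two-dimensional space. The ratio $m=\psi_1/\psi_2$ satisfies
\begin{equation}\label{ric}
\partial m=(m-a)(\lambda^{-1}-bm),\qquad \db m=(1-am)(\bar b-\lambda m).
\end{equation}

For $\omega\in\T$ let $\ell(x,\omega)=\{x+t\omega\colon t\geqslant0\}$. Suppose that the eigenfunctions bounded on $\ell(x,\omega)$ are the multiples of a single $\psi$, with $\psi_2(x)\ne0$. Then we define the scattering data by
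\begin{equation}\label{data}
m(x,\lambda,\omega)=\frac{\psi_1(x)}{\psi_2(x)},\qquad f(x,\lambda)=m\Bigl(x,\lambda,\frac{\lambda}{|\lambda|}\Bigr).
\end{equation}
The ray used for $f$ turns with $\lambda$, so the definition alone does not make $f$ holomorphic.

We will use the following classical results of Schur, Szeg\H{o}, Verblunsky, Geronimus and Heine.

\begin{statement}[see \cite{Sch} and {\cite[Chapters 1--3]{Si}}]\label{classical}
\leavevmode
\begin{enumerate}
\item\label{st_schur} Algorithm (\ref{schur}) is a bijection from the holomorphic maps $g\colon\D\to\D$ onto the set formed by all infinite sequences $(\alpha_n)_{n\geqslant 0}$ in $\D$ and all finite sequences $(\alpha_0,\dots,\alpha_N)\in\D^N\times\T$, $N\geqslant 1$. The latter correspond to the Blaschke products of degree $N$.
\item\label{st_szego} $\sum_{n\geqslant0}\ln(1-|\alpha_n|^2)=\frac1{2\pi}\int_0^{2\pi}\ln(1-|g(e^{i\theta})|^2)\,d\theta$, where both sides may equal $-\infty$.
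\item\label{st_measure} Let $k\geqslant2$. The formula
\begin{equation}\label{measure}
\frac1{1-\lambda g(\lambda)}=\frac1{\mu(\T)}\int_\T\frac{d\mu(\zeta)}{1-\bar\zeta\lambda}
\end{equation}
is a bijection between the Blaschke products $g$ of degree $k-1$ and the positive measures $\mu=\sum_{j=1}^kc_j\delta_{\zeta_j}$ with $k$ atoms, taken up to a positive factor. Put $w_I=\prod_{j\in I}c_j\prod_{j,l\in I,\,j<l}|\zeta_j-\zeta_l|^2$, $D_0=1$ and $D_n=\det\bigl(\int\zeta^{j-l}d\mu\bigr)_{0\leqslant j,l<n}$. Then for $1\leqslant n<k$
\[
D_n=\sum_{|I|=n}w_I,\qquad \alpha_{n-1}=\frac{(-1)^{n-1}}{D_n}\sum_{|I|=n}w_I\prod_{j\in I}\bar\zeta_j,\qquad 1-|\alpha_{n-1}|^2=\frac{D_{n+1}D_{n-1}}{D_n^2}.
\]
\end{enumerate}
\end{statement}

The inverse problem will be solved by means of the system
\begin{equation}\label{lattice}
\partial\gamma_n=\rho_n\gamma_{n+1},\qquad \db\gamma_n=-\rho_n\gamma_{n-1},\qquad \rho_n=1-|\gamma_n|^2,\quad n\in\Z .
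\end{equation}
This system belongs to the Ablowitz--Ladik hierarchy. Its relations to the two-dimensional Toda lattice, to the complex sine-Gordon equation and to Toeplitz determinants are known, see \cite{V}, \cite{BP}, \cite{AvM}, \cite{Go}. It is invariant under multiplication of all $\gamma_n$ by a constant of modulus one, and under the reflection $\gamma_n\mapsto(-1)^n\bar\gamma_{-n}$. We call a sequence symmetric if
\begin{equation}\label{sym}
\gamma_{-n}=(-1)^n\bar\gamma_n .
\end{equation}
With $p_n=|\gamma_n|^2$ and $J_n=\gamma_{n+1}\bar\gamma_n$, system (\ref{lattice}) gives
\begin{equation}\label{laws}
\partial\rho_n=-\rho_n(J_n-J_{n-1}),\qquad \db J_n=p_{n+1}-p_n,\qquad |J_n|\leqslant\tfrac12(p_n+p_{n+1}).
\end{equation}

\section{Proof of Theorem \ref{main}}\label{main_section}

The proof rests on five lemmas, which are proved in Section \ref{lemmas_section}. In Lemmas \ref{cone} and \ref{shift} a solution $u\in\mathcal U$ is fixed.

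\begin{lemma}\label{grad}
Let $u$ be a solution of (\ref{SG}) with bounded gradient, for instance a bounded solution. Then either $u$ is unbounded and depends on one Cartesian coordinate only, after a rotation, or $|\nabla u|\leqslant2|\cos(u/2)|$ on $\R^2$. In the second case $u$ is, modulo $2\pi$, the constant $\pi$ or an element of $\mathcal U$.
\end{lemma}

\begin{lemma}\label{cone}
Let $0<|\lambda_0|<1$ and $\omega_0=\lambda_0/|\lambda_0|$. There are $\varepsilon\in(0,\frac12)$ and neighborhoods $\mathcal N\subset\D\setminus\{0\}$ of $\lambda_0$ and $\mathcal O\subset\T$ of $\omega_0$ such that the following holds for all $\lambda\in\mathcal N$, $\omega\in\mathcal O$, $x\in\R^2$.
\begin{enumerate}
\item An eigenfunction $\psi$ is bounded on $\ell(x,\omega)$ if and only if
\begin{equation}\label{H}
H=|\psi_1|^2-|\psi_2|^2-2\varepsilon a\Re(\psi_1\bar\psi_2)\leqslant0
\end{equation}
everywhere on $\ell(x,\omega)$.
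\item The function $m(x,\lambda,\omega)$ is well defined and holomorphic in $\lambda\in\mathcal N$.
\item $|m(x,\lambda_0,\omega_0)|<1$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{shift}
An eigenfunction that is bounded on $\ell(x,\omega)$ is bounded on $\ell(x+\eta,\omega)$ for every $\eta\in\R^2$. In particular, for $\lambda,\omega$ as in Lemma \ref{cone}, the function $m(\cdot,\lambda,\omega)$ satisfies both equations (\ref{ric}).
\end{lemma}

\begin{lemma}\label{step}
Let $F(x,\lambda)$ be smooth on $\R^2\times\D$ and holomorphic in $\lambda$, with $|F|\leqslant1$, and let $\alpha=F(\cdot,0)$. Suppose that for some function $\alpha_-(x)$ with $|\alpha_-|\leqslant1$
\begin{equation}\label{ric_gen}
\partial F=(F-\alpha)(\lambda^{-1}+\bar\alpha_-F),\qquad \db F=-(1-\bar\alpha F)(\alpha_-+\lambda F),\qquad\lambda\neq0 .
\end{equation}
Then either $\alpha$ is a constant of modulus one, or $|\alpha|<1$ on $\R^2$. In the second case put $F_+=\lambda^{-1}(F-\alpha)/(1-\bar\alpha F)$ and $\alpha_+=F_+(\cdot,0)$. Then
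\begin{equation}\label{step_lattice}
\partial\alpha=(1-|\alpha|^2)\alpha_+,\qquad\db\alpha=-(1-|\alpha|^2)\alpha_-,
\end{equation}
and $F_+$ satisfies the same hypotheses as $F$, with $(\alpha,\alpha_+)$ in place of $(\alpha_-,\alpha)$.
\end{lemma}

\begin{lemma}\label{flow}
For any initial values $\gamma_n(0)\in\overline\D$, $n\in\Z$, system (\ref{lattice}) has a unique smooth solution on $\R^2$ with $|\gamma_n|\leqslant1$. If $|\gamma_n(0)|<1$, then $|\gamma_n|<1$ everywhere; if $|\gamma_n(0)|=1$, then $\gamma_n$ is constant. Symmetric initial values give a symmetric solution. For two solutions $\gamma$, $\gamma'$ and any $N\geqslant1$,
\begin{equation}\label{stab}
|\gamma_0(x)-\gamma_0'(x)|\leqslant e^{3|x|}\max_{|n|<N}|\gamma_n(0)-\gamma_n'(0)|+\frac{2\,(3|x|)^N}{N!}.
\end{equation}
\end{lemma}

We now derive the theorem. Let $u\in\mathcal U$. By Lemma \ref{cone}, $f(x,\lambda)$ is defined for $0<|\lambda|<1$, and $|f|<1$.

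Fix $\lambda_0$, and take $\lambda\in\mathcal N$. Let $\psi\ne0$ be an eigenfunction bounded on $\ell(0,\omega_0)$. By Lemma \ref{shift}, it is bounded on every translate of this ray. Hence (\ref{H}) holds on the whole plane. Now regard $\psi$ as evolving in another direction $\omega\in\mathcal O$. By Lemma \ref{cone}, an eigenfunction that keeps the property (\ref{H}) under this evolution is bounded on $\ell(x,\omega)$. Comparing the two descriptions of $\psi$, we find that
\begin{equation}\label{key}
m(x,\lambda,\omega)=m(x,\lambda,\omega_0),\qquad x\in\R^2,\ \lambda\in\mathcal N,\ \omega\in\mathcal O .
\end{equation}
In particular, $f(x,\lambda)=m(x,\lambda,\omega_0)$ for $\lambda$ near $\lambda_0$. So $f(x,\cdot)$ is holomorphic in $\D\setminus\{0\}$. Being bounded, it extends holomorphically to $\D$.

For $\lambda\neq0$ the function $f(x,\lambda)$ is the ratio of the components of the eigenfunction with value $(f(0,\lambda),1)^t$ at $x=0$. It is therefore smooth in $(x,\lambda)$ and satisfies (\ref{ric}). By the Cauchy formula it is smooth on $\R^2\times\D$. The left side of the first equation (\ref{ric}) is regular at $\lambda=0$, so $f(x,0)=a(x)$. Thus $f$ satisfies (\ref{ric_gen}) with $\alpha=a$ and $\alpha_-=-\bar b$.

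Applying Lemma \ref{step} repeatedly, we see that the Schur parameters of $f(x,\cdot)$ are the functions $\gamma_n(x)$ of (\ref{rec}) and that item 1 holds. In particular, $f_u=f(0,\cdot)\in\mathcal S$.

Let $N=\deg f_u\leqslant\infty$ and define $\gamma_{-n}$ by (\ref{sym}). Since $\gamma_1=b$, we have $\gamma_{-1}=-\bar b$. By (\ref{step_lattice}), equations (\ref{lattice}) hold for $0\leqslant n<N$, and by reflection they hold for $|n|<N$. If $N<\infty$, these equations form a closed finite system, because $\gamma_{\pm N}$ are constants. Uniqueness for ordinary differential equations along rays from the origin now gives the following inversion rule:
\begin{quote}
$(*)$\quad $u=2\arcsin\gamma_0$, where $\gamma$ is the symmetric solution from Lemma \ref{flow} whose initial values for $n\geqslant0$ are the Schur parameters of $f_u$, continued in $\overline\D$ in any way if $\deg f_u<\infty$.
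\end{quote}
Hence the map $u\mapsto f_u$ is injective.

To prove that it is surjective, take $g\in\mathcal S$ and build $\gamma$ from the Schur parameters of $g$ as in $(*)$. Then $\gamma_0$ is real and $|\gamma_0|<1$. For $u=2\arcsin\gamma_0$ we obtain $\partial u=2\sqrt{\rho_0}\,\gamma_1$ and
\[
\Delta u=-2\gamma_0\sqrt{\rho_0}\,|\gamma_1|^2-2\sqrt{\rho_0}\,\rho_1\gamma_0=-2\gamma_0\sqrt{\rho_0}=-\sin u .
\]
So $u\in\mathcal U$. The first equation (\ref{lattice}) is the recursion (\ref{rec}), and therefore $f_u=g$.

It remains to prove continuity in both directions. Suppose that $f_{u_j}\to f_u$. By (\ref{schur}), each Schur parameter of $f_u$ is the limit of the corresponding parameters of $f_{u_j}$. Continue the finite parameter sequences of the $f_{u_j}$ by zeros. Any subsequence has a further subsequence along which all entries converge, and the limit is a continuation of the parameter sequence of $f_u$. By $(*)$ and (\ref{stab}), $u_j\to u$ along this subsequence. Hence $u_j\to u$.

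Conversely, suppose that $u_j\to u$ in $\mathcal U$. The family $f_{u_j}$ is normal. Any of its limit points $g$ has $g(0)=\sin(u(0)/2)\in(-1,1)$, so $g\in\mathcal S$. By the previous paragraph, the solution corresponding to $g$ is $u$. Thus $f_{u_j}\to f_u$. \qed

\section{Proofs of Theorems \ref{degree}, \ref{planch}}\label{size_section}

In this section $\gamma_n$ is the symmetric sequence associated with $u$. Thus $p_0=\sin^2(u/2)$, $2\rho_0=W(u)$ and $p_{-n}=p_n$. If $\deg f_u=\infty$, we put
\[
q_n=-\ln\rho_n\geqslant p_n,\qquad Q_n=\sum_{|k|<n}(n-|k|)\,q_k .
\]
From (\ref{laws}) we get
\begin{equation}\label{toda}
\partial q_n=J_n-J_{n-1},\qquad \Delta q_n=p_{n+1}-2p_n+p_{n-1},\qquad \Delta Q_n=2(p_n-p_0).
\end{equation}
Let $\langle\cdot\rangle_r$ denote the mean over the circle $|x|=r$. Then
\begin{equation}\label{mean}
\langle Q_n\rangle_r=Q_n(0)+\int_0^r\frac1{\pi t}\int_{B_t}(p_n-p_0)\,dx\,dt .
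\end{equation}

\begin{proof}[Proof of Theorem \ref{degree}]
We first prove (\ref{approx}). If $\deg f_u\leqslant N$, take $u_N=u$. Otherwise let $u_N$ be the solution with Schur parameters $\gamma_0(0),\dots,\gamma_{N-1}(0),1$, and use $(*)$ and (\ref{stab}). For the other assertions we distinguish two cases.

\medskip\noindent(i) $\deg f_u=N<\infty$.

\medskip
Put $c=-\bar\gamma_{-N}$. Let $g$ be the Blaschke product of degree $2N-1$ with Schur parameters $c\gamma_{-N+1}(0),\dots,c\gamma_N(0)$. Let $\mu=\sum_{j=1}^{2N}c_j\delta_{\zeta_j}$ correspond to $g$ by (\ref{measure}), so that the $\zeta_j$ are the zeros of $1-\lambda g(\lambda)$.

We claim that the set of atoms is invariant under $\zeta\mapsto-\zeta$. Let
\[
K_n=\begin{pmatrix}1&\gamma_n(0)\\ \overline{\gamma_n(0)}&1\end{pmatrix},\qquad
\Lambda=\begin{pmatrix}\lambda&0\\0&1\end{pmatrix},\qquad \sigma=\begin{pmatrix}-1&0\\0&1\end{pmatrix}.
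\]
The inverse of a step of (\ref{schur}) with parameter $\gamma_n(0)$ is the M\"obius map with matrix $K_n\Lambda$, and $\bar cg$ has the parameters $\gamma_{-N+1}(0),\dots,\gamma_N(0)$. Hence the atoms are the zeros on $\T$ of
\[
\Pi(\lambda)=(\bar\gamma_{-N},1)\,\Lambda K_{-N+1}\Lambda\cdots\Lambda K_{N-1}\Lambda\,(\gamma_N,1)^t .
\]
By (\ref{sym}), $K_{-n}^t=\sigma^nK_n\sigma^n$ and $(\gamma_N,1)=(\bar\gamma_{-N},1)\sigma^N$. Transposing the product therefore replaces each $\Lambda$ by $\sigma\Lambda$. So $\Pi(\lambda)=\Pi(-\lambda)$, which proves the claim. We number the atoms so that $\zeta_{j+N}=-\zeta_j$.

Now let $G(x,\lambda)$ correspond by (\ref{measure}) to the measure $\mu_x=e^{x\cdot\zeta}\mu$, and let $\alpha_n(x)$ be its Schur parameters. We have $\partial\mu_x=\bar\zeta\mu_x$, $\db\mu_x=\zeta\mu_x$ and $\alpha_0=\int\bar\zeta\,d\mu_x/\mu_x(\T)$. Hence $h=1/(1-\lambda G)$ satisfies
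\[
\partial h=\frac{h-1}{\lambda}-\alpha_0h,\qquad \db h=\bar\alpha_0+\lambda h-\bar\alpha_0h .
\]
Equivalently, $\partial G=(G-\alpha_0)(\lambda^{-1}-G)$ and $\db G=(1-\bar\alpha_0G)(1-\lambda G)$. This is (\ref{ric_gen}) with $\alpha_-=-1=c\gamma_{-N}$. By Lemma \ref{step}, the functions $\alpha_n$ and $c\gamma_{n-N+1}$, $0\leqslant n<2N$, solve the same finite system. They agree at $x=0$, so they agree everywhere. In particular, $\gamma_0=\bar c\,\alpha_{N-1}$, where $\bar c=(-1)^{N-1}\bar\gamma_N$. Since $\gamma_0$ is real, item \ref{st_measure} of Statement \ref{classical} gives (\ref{explicit}).

For the measure $\mu_x$ we have $D_n=\det(\db^j\partial^lD_1)_{0\leqslant j,l<n}$. The Jacobi identity for determinants gives $D_N\Delta D_N-\partial D_N\,\db D_N=D_{N+1}D_{N-1}$, that is, $\rho_0=\Delta\ln D_N$. For $\omega\in\T$, the radial derivative of $\ln D_N$ at $R\omega$ is the average of the numbers $\sum_{j\in I}\omega\cdot\zeta_j$, $|I|=N$, with the weights $w_I(R\omega)$. It is bounded, and as $R\to\infty$ it tends to the largest of these numbers, which is $\sum_{j=1}^N|\omega\cdot\zeta_j|$. Therefore
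\[
\lim_{R\to\infty}\frac1R\int_{B_R}\rho_0\,dx=N\int_0^{2\pi}|\cos\theta|\,d\theta=4N,
\]
and (\ref{deg_formula}) follows.

\medskip\noindent(ii) $\deg f_u=\infty$.

\medskip
The Pohozaev identity $2\int_{B_R}W=R\int_{\partial B_R}(W+\frac12|\nabla u|^2-u_r^2)$ and Modica's estimate give the monotonicity formula of \cite{Sm}:
\[
\frac{d}{dR}\Bigl(\frac1R\int_{B_R}W\Bigr)=\frac1{2R}\int_{\partial B_R}\Bigl(W-\frac12|\nabla u|^2+u_r^2\Bigr)\geqslant0 .
\]
So the limit in (\ref{deg_formula}) exists. Suppose that it is finite. Then $\int_{B_t}\rho_0\leqslant Ct$ for all $t>0$. Since $Q_n\geqslant nq_0$ and $p_n-p_0\leqslant\rho_0$, formula (\ref{mean}) yields $n\langle q_0\rangle_r\leqslant Q_n(0)+Cr/\pi$ for every $n$. Hence $\langle q_0\rangle_r=o(r)$. By (\ref{toda}) and (\ref{sym}),
\[
|\nabla q_0|^2=4p_0p_1,\qquad\Delta q_0=2(\rho_0-\rho_1).
\]
Thus $q_0$ is nonnegative and Lipschitz, and $\int_{B_R}q_0=o(R^3)$. It follows that $\sup_{B_R}q_0=o(R)$.

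Let $\chi(x)=\chi_0(x/R)$, where $0\leqslant\chi_0\in C_c^\infty(B_1)$ and $\int\chi_0=1$. Then
\begin{gather*}
\int\chi\rho_1=\int\chi\rho_0-\frac12\int q_0\Delta\chi=O(R),\\
\int\chi|\nabla q_0|^2=\frac12\int q_0^2\Delta\chi-\int\chi q_0\Delta q_0\leqslant o(R^2)+2\int\chi q_0\rho_1=o(R^2).
\end{gather*}
On the other hand, $|\nabla q_0|^2\geqslant4(1-\rho_0-\rho_1)$, so $\int\chi|\nabla q_0|^2\geqslant4R^2-O(R)$. This contradiction shows that the limit in (\ref{deg_formula}) is infinite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{planch}]
Note that $u^2/\pi^2\leqslant p_0\leqslant u^2/4$. If $\deg f_u<\infty$, both conditions of the theorem fail: the first by (\ref{deg_formula}), and the second because $|f_u|=1$ on $\T$. So let $\deg f_u=\infty$. By item \ref{st_szego} of Statement \ref{classical}, the right side of (\ref{planch_formula}) equals
\[
M=\sum_{n\in\Z}q_n(0)=\lim_{n\to\infty}\frac{Q_n(0)}n\in[0,\infty].
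\]

\medskip\noindent(i) Suppose that $\int_{B_t}p_0\leqslant C_0t$ for all $t>0$. We show that $M<\infty$.

\medskip
Let $R\geqslant1$ and $A_k=\int e^{-|x|/R}p_k\,dx$. Then $A_0\leqslant C_0R$. Integration by parts in (\ref{laws}) gives $A_{k+1}-A_k\leqslant(A_k+A_{k+1})/(2R)$, whence $A_{k+1}\leqslant e^{2/R}A_k$. With $C_1=e^3C_0$ we obtain
\[
\int_{B_R}p_k\,dx\leqslant C_1R,\qquad|k|\leqslant R .
\]
Fix $\delta\in(0,1)$ with $4\delta C_1\leqslant\pi/2$, and let $n$ be the integer part of $\delta R$. Let $\Omega$ be the set of points of $B_R$ at which $p_k\leqslant\frac12$ for all $|k|<n$. By Chebyshev's inequality, $|\Omega|\geqslant\frac12|B_R|$. On $\Omega$ we have $q_k\leqslant2p_k$ for these $k$, so $\int_\Omega Q_n\leqslant2n^2C_1R$. Also $|\nabla Q_n|\leqslant\sum_{-n\leqslant k<n}|J_k|$, so $\int_{B_R}|\nabla Q_n|\leqslant2nC_1R$. By the Poincar\'e inequality,
\[
\int_{B_R}Q_n\leqslant C\Bigl(R\int_{B_R}|\nabla Q_n|+\int_\Omega Q_n\Bigr)=O(R^3).
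\]
By (\ref{mean}), $Q_n(0)\leqslant\langle Q_n\rangle_r+C_0r/\pi$. Averaging over $B_R$ gives $Q_n(0)=O(R)=O(n)$. Hence $M<\infty$.

\medskip\noindent(ii) Suppose that $M<\infty$. We prove (\ref{planch_formula}), which also gives the required bound on $\int_{B_R}u^2$.

\medskip
For $0<\delta<1$ let $M_\delta(x)=\sum_n e^{-\delta|n|}q_n(x)$. The series can be differentiated term by term, since $|\nabla q_n|\leqslant2$. Summation by parts in (\ref{toda}) and the bound on $J_n$ in (\ref{laws}) give $|\nabla M_\delta|\leqslant C\delta M_\delta$. Applying Gronwall's inequality and letting $\delta\to0$, we find that
\begin{equation}\label{mass}
\sum_{n\in\Z}q_n(x)=M,\qquad x\in\R^2 .
\end{equation}
By Dini's theorem the series converges locally uniformly. So do $\sum p_n$ and $\sum|J_n|$, and both sums are at most $M$. This justifies the termwise operations below.

Next we show that $E=\sum_n(q_n-p_n)$ is small on average, by an estimate of interaction Morawetz type. Put $s_n=\sum_{k\leqslant n}q_k$, so that $\db s_n=\bar J_n$, and put $Y=\sum_n(M-2s_n)J_n$. Then $|Y|\leqslant M^2$ and
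\[
\db Y=\sum_n(M-2s_n)(p_{n+1}-p_n)-2\sum_n|J_n|^2=2\sum_nq_np_n-2\sum_np_np_{n+1}\geqslant2\sum_n(q_n-p_n)p_n .
\]
By the divergence theorem, $\int_{B_R}\sum_n(q_n-p_n)p_n\leqslant\pi RM^2$. We have $q_n-p_n\leqslant p_nq_n$. Separating the terms with $p_n\leqslant\delta$ from the others, we get $E\leqslant\delta M+\delta^{-1}\sum_n(q_n-p_n)p_n$ for every $\delta>0$. Hence
\begin{equation}\label{small}
\int_{B_R}E\,dx=o(R^2).
\end{equation}

For $\xi\in\R$ and $y\in\R^2$ put
\[
\Phi_R(y)=\sum_nq_n(Ry)e^{in\xi/R},\qquad \Psi_R(y)=\sum_np_n(Ry)e^{in\xi/R},\qquad\xi_R=2R\sin\frac{\xi}{2R}.
\]
By (\ref{toda}) and (\ref{mass}),
\begin{equation}\label{helm}
\Delta\Phi_R=-\xi_R^2\Psi_R,\qquad|\Phi_R|,|\Psi_R|\leqslant M,\qquad|\partial\Phi_R|,|\db\Phi_R|\leqslant|\xi|M .
\end{equation}
Fix $\xi$ and let $R\to\infty$. Then $\Phi_R(0)\to M$, and $\Phi_R-\Psi_R\to0$ in $L^1_{loc}$ by (\ref{small}). The family $\Phi_R$ is relatively compact for locally uniform convergence. Each limit point $\Phi$ satisfies $\Delta\Phi+\xi^2\Phi=0$ and $\Phi(0)=M$. Such a function has the same means over circles centered at $0$ as $Me^{i\xi y_1}$. So for every radial $\chi\in C_c^\infty(\R^2)$,
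\[
G_R(\xi):=\int\chi\Psi_R\,dy\longrightarrow M\int\chi(y)e^{i\xi y_1}dy .
\]
By (\ref{helm}), $\xi_R^2G_R=-\int\Phi_R\Delta\chi$. Hence $|G_R(\xi)|\leqslant C/(1+\xi^2)$ for $|\xi|\leqslant\pi R$, with $C$ independent of $R$. By dominated convergence and Fourier inversion,
\[
\frac1R\int\chi\Bigl(\frac xR\Bigr)p_0(x)\,dx=\frac1{2\pi}\int_{-\pi R}^{\pi R}G_R(\xi)\,d\xi\longrightarrow M\int_\R\chi(0,t)\,dt .
\]
Approximating the indicator function of $B_1$ from above and from below by such $\chi$, we obtain $R^{-1}\int_{B_R}p_0\to2M$. This is (\ref{planch_formula}).
\end{proof}

\section{Proofs of Lemmas \ref{grad}--\ref{flow}}\label{lemmas_section}

\begin{proof}[Proof of Lemma \ref{grad}]
Solutions of (\ref{SG}) are smooth, and bounded solutions have bounded gradient, by interior elliptic estimates. Put $P=|\nabla u|^2-2W(u)$. Where $\nabla u\neq0$, let $\theta$ be a local branch of the polar angle of $\nabla u$. Using $W'(u)=\Delta u$ and denoting derivatives by subscripts, we find
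\[
P_1=2(u_2u_{12}-u_1u_{22})=-2|\nabla u|^2\theta_2,\qquad P_2=2(u_1u_{12}-u_2u_{11})=2|\nabla u|^2\theta_1 .
\]
Hence $\operatorname{div}(|\nabla u|^{-2}\nabla P)=0$ where $\nabla u\ne0$.

Suppose that $\sup P>\delta>0$, and let $w=\max(P-\delta,0)$. This function is bounded, and $|\nabla u|^2\geqslant\delta$ on its support. Testing the equation with $\chi^2w$, where $\chi\in C_c^\infty(\R^2)$, we get
\[
\int\chi^2\frac{|\nabla w|^2}{|\nabla u|^2}\leqslant4\int\frac{w^2|\nabla\chi|^2}{|\nabla u|^2}\leqslant C\int|\nabla\chi|^2 .
\]
In the plane there are cut-off functions $\chi\to1$ with $\int|\nabla\chi|^2\to0$. So $w$ is constant, and $P$ is a positive constant. Then $\nabla u$ has a constant direction and $|\nabla u|^2\geqslant P$. This is the first alternative.

If $P\leqslant0$, then $|\nabla u|\leqslant2|\cos(u/2)|$. By Gronwall's inequality, $\cos(u/2)$ vanishes either everywhere or nowhere. This gives the last assertion.
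\end{proof}

\begin{proof}[Proof of Lemma \ref{cone}]
Let a dot denote the derivative in the direction $\omega$. Then $\dot\psi=\frac12(\omega U+\bar\omega V)\psi$ and $\dot a=(1-a^2)\Re\beta$, where $\beta=\omega b$. Write $H=H_0-\varepsilon H_1$, with $H_0=|\psi_1|^2-|\psi_2|^2$ and $H_1=2a\Re(\psi_1\bar\psi_2)$. The derivatives $\dot H_0$ and $\dot H_1$ are Hermitian forms in $\psi$ whose coefficients are continuous functions of $a,\beta,\lambda,\omega$. We consider them on the compact set
\[
\mathcal K=\{(a,\beta,\psi)\colon -1\leqslant a\leqslant1,\ |\beta|\leqslant1,\ |\psi|=1\}.
\]

Take $\omega=\omega_0$ and $\lambda=\lambda_0=r\omega_0$. Then
\[
\omega U+\bar\omega V=\begin{pmatrix}d&\bar\beta-a/r\\ \beta-ar&-d\end{pmatrix},\qquad d=\frac{r^{-1}-r}2+ia\Im\beta,
\]
and therefore
\begin{equation}\label{H0}
\dot H_0=\frac{r^{-1}-r}2\Bigl(|\psi_1-a\psi_2|^2+(1-a^2)|\psi_2|^2\Bigr)\geqslant0 .
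\end{equation}
On $\mathcal K$ this vanishes only if $a=\pm1$ and $\psi_1=a\psi_2$. At such points $\dot a=0$, $H_1=1$, and $\psi$ is an eigenvector of $\omega U+\bar\omega V$ with the eigenvalue
\[
\nu=a\Re\beta-\frac{r+r^{-1}}2<0 .
\]
So $\dot H_1=\nu<0$ at these points. By compactness, $\dot H>0$ on $\mathcal K$ if $\varepsilon\in(0,\frac12)$ is small enough. By continuity there are $c>0$ and neighborhoods $\mathcal N$, $\mathcal O$ such that
\begin{equation}\label{lyap}
\dot H\geqslant c|\psi|^2\qquad\text{for all eigenfunctions, if }\lambda\in\mathcal N,\ \omega\in\mathcal O .
\end{equation}

If $H>0$ at some point of $\ell(x,\omega)$, then (\ref{lyap}) and the bound $H\leqslant2|\psi|^2$ show that $H$ grows exponentially. So $\psi$ is unbounded on the ray. If $H\leqslant0$ on the ray, then (\ref{lyap}) shows that $|\psi|^2$ is integrable along it. Since $|\dot\psi|\leqslant C|\psi|$, it follows that $\psi\to0$. This proves item 1.

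The eigenfunctions bounded on $\ell(x,\omega)$ form a linear space on which $H(x)\leqslant0$. The form $H(x)$ is indefinite, so this space has dimension at most one. Note also that $H\leqslant0$ implies $|\psi_1|\leqslant2|\psi_2|$. Let $\psi^T$ be the eigenfunction equal to $(0,1)^t$ at $x+T\omega$. By (\ref{lyap}), it has $H<0$ on the segment from $x$ to $x+T\omega$. Hence $m_T(\lambda)=\psi_1^T(x)/\psi_2^T(x)$ is holomorphic in $\mathcal N$, and $|m_T|\leqslant2$. If $m$ is a limit point of $m_T(\lambda)$ as $T\to\infty$, then the eigenfunction equal to $(m,1)^t$ at $x$ has $H\leqslant0$ on the whole ray. So the dimension is exactly one, and $m_T(\lambda)\to m(x,\lambda,\omega)$ for each $\lambda\in\mathcal N$. By Vitali's theorem the limit is holomorphic. This proves item 2.

Finally, let $\lambda=\lambda_0$, $\omega=\omega_0$, and let $\psi\neq0$ be bounded on the ray. Since $|a|<1$, formula (\ref{H0}) shows that $H_0$ is strictly increasing along the ray. It tends to $0$, so $H_0(x)<0$. This is item 3.
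\end{proof}

\begin{proof}[Proof of Lemma \ref{shift}]
The matrices (\ref{lax}) are bounded on $\R^2$ for each fixed $\lambda\ne0$. Hence $|\psi(y+\eta)|\leqslant e^{C|\eta|}|\psi(y)|$ for all $y$, which gives the first assertion. Thus the same eigenfunction serves in (\ref{data}) for all $x$, and the second assertion follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{step}]
Put $\rho=1-|\alpha|^2$. Letting $\lambda\to0$ in (\ref{ric_gen}), we get $\partial\alpha=\partial_\lambda F(\cdot,0)$ and $\db\alpha=-\rho\alpha_-$. By the Schwarz--Pick inequality, $|\partial\alpha|\leqslant\rho$. Hence $|\nabla\rho|\leqslant2\rho$, and $\rho$ vanishes either everywhere or nowhere. In the first case $\alpha$ is constant. In the second case $F_+$ is smooth and holomorphic in $\lambda$, and $|F_+|\leqslant1$ by the Schwarz lemma. Also $\partial_\lambda F(\cdot,0)=\rho\alpha_+$, which gives (\ref{step_lattice}). The equations for $F_+$ are derived in the Appendix.
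\end{proof}

\begin{proof}[Proof of Lemma \ref{flow}]
In the direction $\omega\in\T$, system (\ref{lattice}) reads
\begin{equation}\label{ray_ode}
\dot\gamma_n=\tfrac12\rho_n(\omega\gamma_{n+1}-\bar\omega\gamma_{n-1}).
\end{equation}
The right side is a polynomial vector field on $\ell^\infty(\Z)$, regarded as a real Banach space. Along its trajectories $\dot\rho_n$ equals $\rho_n$ times a continuous function, so the sign of each $\rho_n$ is preserved. In particular, the closed unit ball is invariant and the flow on it is global. The fields for $\omega=1$ and $\omega=i$ commute (see the Appendix). So their flows commute, and their composition is the required solution on $\R^2$. If $\rho_n=0$, then $\gamma_n$ is constant by (\ref{ray_ode}).

For two solutions put $d_k(t)=\max_{|n|\leqslant k}|\gamma_n(t\omega)-\gamma_n'(t\omega)|$. By (\ref{ray_ode}),
\[
d_k(t)\leqslant d_k(0)+3\int_0^td_{k+1}(s)\,ds .
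\]
Iterating $N$ times and using $d_N\leqslant2$, we obtain (\ref{stab}). The same estimate holds with the index $0$ shifted to any other index, and letting $N\to\infty$ gives uniqueness. The assertion on symmetric data follows from uniqueness and the reflection invariance of (\ref{lattice}).
\end{proof}

\appendix
\section{Appendix}

\noindent\emph{Compatibility of the system (\ref{lax}).} The matrix $Z=\db U-\partial V+[U,V]$ is traceless. By (\ref{ab}), $\db(ab)=\partial(a\bar b)=|b|^2-a^2$, and
\begin{align*}
Z_{11}&=(|b|^2-a^2)+a^2-|b|^2=0,\\
Z_{12}&=-\lambda^{-1}(1-a^2)\bar b+(1-|b|^2)a+(\lambda^{-1}+ab)\bar b-a\lambda^{-1}(\lambda+a\bar b)=0,\\
Z_{21}&=-(1-|b|^2)a+\lambda(1-a^2)b-b(\lambda+a\bar b)+a\lambda(\lambda^{-1}+ab)=0 .
\end{align*}

\medskip
\noindent\emph{Equations for $F_+$ in Lemma \ref{step}.} Let $g=\lambda F_+=(F-\alpha)/(1-\bar\alpha F)$. For $D=\partial$ or $D=\db$,
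\[
Dg=\frac{\rho\,DF-(1-\bar\alpha F)D\alpha+F(F-\alpha)D\bar\alpha}{(1-\bar\alpha F)^2}.
\]
We also have $1+\bar\alpha g=\rho/(1-\bar\alpha F)$ and $\alpha+g=\rho F/(1-\bar\alpha F)$. By (\ref{step_lattice}), $\partial\bar\alpha=-\rho\bar\alpha_-$ and $\db\bar\alpha=\rho\bar\alpha_+$. When (\ref{ric_gen}) is substituted, the terms containing $\alpha_-$ and $\bar\alpha_-$ cancel, and we are left with
\begin{align*}
\partial g&=\rho\,\frac{\lambda^{-1}(F-\alpha)-\alpha_+(1-\bar\alpha F)}{(1-\bar\alpha F)^2}=(F_+-\alpha_+)(1+\bar\alpha g),\\
\db g&=\rho F\,\frac{-\lambda(1-\bar\alpha F)+\bar\alpha_+(F-\alpha)}{(1-\bar\alpha F)^2}=-\lambda(1-\bar\alpha_+F_+)(\alpha+g).
\end{align*}
Division by $\lambda$ gives (\ref{ric_gen}) for $F_+$.

\medskip
\noindent\emph{Compatibility of the system (\ref{lattice}).} Differentiating the right sides by means of the system itself, we find
\begin{align*}
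\db(\rho_n\gamma_{n+1})&=\rho_n(\bar\gamma_n\gamma_{n-1}-\gamma_n\bar\gamma_{n+1})\gamma_{n+1}-\rho_n\rho_{n+1}\gamma_n=\rho_n(\bar\gamma_n\gamma_{n-1}\gamma_{n+1}-\gamma_n),\\
\partial(-\rho_n\gamma_{n-1})&=\rho_n(\bar\gamma_n\gamma_{n+1}-\gamma_n\bar\gamma_{n-1})\gamma_{n-1}-\rho_n\rho_{n-1}\gamma_n=\rho_n(\bar\gamma_n\gamma_{n-1}\gamma_{n+1}-\gamma_n).
\end{align*}
The two expressions agree, so the vector fields (\ref{ray_ode}) commute.

\end{document}
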